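\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
{\theoremstyle{definition} \newtheorem{defin}[theorem]{Definition}}
{\theoremstyle{remark} \newtheorem{remark}[theorem]{Remark}}

\newcommand{\Abb}{{\mathbb{A}}}
\newcommand{\Cbb}{{\mathbb{C}}}
\newcommand{\Fbb}{{\mathbb{F}}}
\newcommand{\Hbb}{{\mathbb{H}}}
\newcommand{\Pbb}{{\mathbb{P}}}
\newcommand{\Rbb}{{\mathbb{R}}}
\newcommand{\Zbb}{{\mathbb{Z}}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\qede}{\hfill$\lrcorner$}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
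\DeclareMathOperator{\SP}{SP}

\title{Holomorphic maps and their bivariant Chern classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Chern-Schwartz-MacPherson class extends in exactly one way to a
Grothendieck transformation from constructible functions satisfying the local Euler
condition to even-degree integral bivariant homology, on the category of embeddable
complex analytic spaces and all holomorphic maps. The existence statement removes
the cellularity hypothesis from Brasselet's theorem. The uniqueness statement holds
for arbitrarily singular targets. No compactness or algebraicity is assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A constructible function $\alpha$ on the source of a holomorphic map $f:X\to Y$
satisfies the {\em local Euler condition\/} if its value at each point $x$ equals the
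$\alpha$-weighted Euler characteristic of the nearby fibers in a small ball around~$x$.
These functions form a bivariant theory $\Fbb$. Fulton and MacPherson asked, for
algebraic varieties, whether the Chern class transformation $c_*$ of \cite{Mac}
extends to a Grothendieck transformation
\[
\gamma:\Fbb(X\to Y)\longrightarrow \Hbb(X\to Y)
\]
to bivariant homology (\cite{FM}). Brasselet constructed such a {\em bivariant Chern
class\/} for embeddable complex analytic spaces, under the assumption that the maps
are {\em cellular\/} (\cite{Br}). Sabbah gave a microlocal construction in certain
cases (\cite{Sa2}), and Zhou compared the two over a nonsingular curve (\cite{Zh}).
Brasselet's theorem left two problems, both recorded in the survey \cite{SY1}: can
cellularity be dropped, and is $\gamma$ unique?

Uniqueness was proved by Yokura for nonsingular targets (\cite{Yo}). It was extended
to targets that are homology manifolds by Sch\"urmann (\cite{Sch}) and, with rational
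coefficients, to rational homology manifolds by Brasselet, Sch\"urmann, and Yokura
(\cite{BSY1}). For general targets there are results in which $\Fbb$ or $\Hbb$ is
replaced by an operational variant (\cite{EY,BSY1,BSY2}). The difficulty is that a
class in $\Hbb(X\to Y)$ is not determined by its pull-back to a resolution of $Y$. In
the analytic category one must also do without compactifications, global projections,
and global flattening.

In this paper we settle both problems in the setting of Brasselet's theorem. We prove
that {\em on the category of embeddable complex spaces and all holomorphic maps there is
one and only one bivariant Chern class with values in even-degree integral bivariant
homology\/} (Theorems~\ref{thm:exist} and~\ref{thm:unique}). This class satisfies
\[
\gamma(\one_X)=c(T_f)\bullet[f]
\]
for every smooth map $f:X\to Y$ (Corollary~\ref{cor:conseq}). This is the `strong
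normalization' which Sch\"urmann and Yokura ask about for Brasselet's construction
in~\cite{SY2}.

As in Sabbah's approach, we start from the characteristic cycles of the restrictions
of $\alpha$ to the fibers. By local flattening, they vary continuously in a sense
modeled on the relative cycles of Suslin and Voevodsky (\cite{SV}), and cohomological
descent then gives the family an integral class (Proposition~\ref{prop:cl}). We extract
$\gamma(\alpha)$ from this class by restricting to the zero section, in the manner of
\cite{Gi} and \cite{AMSS}. Our main tool for comparing bivariant classes is that they
are detected on complexifications of real polyhedra, chosen so that the family is well
behaved over each simplex (Corollary~\ref{cor:loc}). This reduces the axioms to
identities on single fibers. It also reduces uniqueness to the case of quotients by
cyclic groups of prime order, where it follows from the vanishing of the odd
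cohomology of these groups (Lemma~\ref{lem:cyclic}).

Families of cycles and the reduction techniques are treated in \S\ref{sec:fam}. The
transformation $\gamma$ is constructed in \S\ref{sec:exist}, and shown to be unique
in~\S\ref{sec:unique}.


\section{Families of cycles}\label{sec:fam}

\subsection{}\label{ss:conv}
Complex spaces are reduced, Hausdorff, and second countable, and fiber products are
given the reduced structure. A space is {\em embeddable\/} if it is a closed analytic
subset of a complex manifold of pure dimension. Bivariant theories are taken on the
category of embeddable spaces, with proper maps confined and all fiber squares
independent. Cohomology has integer coefficients, and
$H^*_C(W)=H^*(W,W\smallsetminus C)$. The {\em support\/} of a constructible function is
the closure of the set where it is nonzero. A subscript denotes restriction to a fiber
or base change.

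For $f:X\to Y$, the group $\Fbb(X\to Y)$ consists of the constructible functions
$\alpha$ on $X$ such that
\[
\alpha(x)=\chi\big(B_\epsilon(x)\cap f^{-1}(y);\alpha\big)
\]
for every $x\in X$, all small $\epsilon$, and all $y$ close enough to $f(x)$. The
product is $(\alpha\bullet\beta)(x)=\alpha(x)\beta(f(x))$, pull-back is composition,
and push-forward is given by weighted Euler characteristics of fibers. We use only the
following standard properties (cf.~\cite{FM,Br,Sa2}).
\begin{itemize}
\item[(E1)] $\Fbb$ is a bivariant theory, and $\one_X\in\Fbb(X\to Y)$ if $f$ is smooth.
The condition is unaffected by extension by zero along a closed embedding.
\item[(E2)] If $Y$ is a disc, then $\alpha_0$ equals the Verdier specialization
$\psi\alpha$ (\cite{Ve}).
\item[(E3)] If $f$ is quasi-finite (that is, has discrete fibers), the condition is
{\em conservation of number:\/} for $y$ near $f(x)$, $\alpha(x)$ is the sum of the
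values of $\alpha$ at the points of $f^{-1}(y)$ near $x$.
\end{itemize}

Bivariant homology is $H^i(X\to Y)=\Hom(Rf_!\Zbb_X,\Zbb_Y[i])$, and as in
\cite{Sch,SY2} we let $\Hbb=\bigoplus_i H^{2i}$. A {\em presentation\/} of $f$ is a
closed embedding over $Y$ of $X$ in an open set $\Omega\subseteq Y\times M$, where $M$
is a manifold, of dimension $n$ say. It gives an identification
\[
H^i(X\to Y)=H^{i+2n}_X(\Omega)\quad.
\]

\begin{defin}
A {\em bivariant Chern class\/} is a system of homomorphisms
$\gamma:\Fbb(X\to Y)\to\Hbb(X\to Y)$ commuting with products, proper push-forwards, and
pull-backs, such that $\gamma(\one_M)=c(TM)\cap[M]$ in $\Hbb(M\to pt)$ for every
manifold~$M$.
\end{defin}

\subsection{}
A countable family of holomorphic maps $\{W_i\to W\}$ is a {\em cover\/} if every point
of $W$ has a neighborhood contained in the image of a compact subset of $\coprod W_i$.
Covers are stable under base change and composition. Locally on $W$ a cover is refined
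by a proper surjection of locally compact spaces, so it is of universal cohomological
descent. Hence, by \cite{De}, 5.3.5, if $W_\bullet\to W$ is a hypercover for this notion
of cover (for example, a \v Cech nerve) and $C\subseteq W$ is closed, with inverse image
$C_\bullet$, then
\begin{equation}\label{eq:descent}
H^*_C(W)\cong H^*(W_\bullet,W_\bullet\smallsetminus C_\bullet)\quad.
\end{equation}
The same holds with any constant coefficients.

Let $Y$ be any complex space, $P$ a manifold of dimension $s$, and
$W\subseteq Y\times P$ an open set. A closed set $C\subseteq W$ is {\em $c$-thin\/} if it
is locally contained in analytic sets whose fibers over $Y$ have codimension at least
$c$ in $P$.

\begin{lemma}\label{lem:thin}
If $C$ is $c$-thin, then $H^i_C(W)=0$ for $i<2c$, and a class in $H^{2c}_C(W)$ is
determined by its restrictions to the groups $H^{2c}_{C_y}(W_y)$, $y\in Y$.
\end{lemma}

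\begin{proof}
In suitable coordinates on $P$, each point of $C$ has arbitrarily small neighborhoods
$B\times D$, with $B$ open in $Y\times\Cbb^{s-c}$ and $D$ a ball in $\Cbb^c$, such that
the projection $\pi:C\cap(B\times D)\to B$ is proper with finite fibers. By Verdier
duality,
\[
H^i_C(B\times D)=\Ext^{i-2c}(\pi_*\Zbb,\Zbb_B)\quad.
\]
This vanishes for $i<2c$. For $i=2c$ it is a group of sheaf homomorphisms. These are
determined by their stalks, that is, by the restrictions of the class to the slices
$\{b\}\times D$. Thus the local cohomology sheaves $\mathcal H^i_C$ vanish for $i<2c$,
so that $H^{2c}_C(W)=\Gamma(W,\mathcal H^{2c}_C)$, and both assertions follow.
\end{proof}

Let $Z=(Z_y)_{y\in Y}$ be a family of analytic cycles of codimension $c$ in the fibers
$W_y$. We say that $Z$ is {\em represented\/} by $u\in H^{2c}_A(W)$ if $A$ is $c$-thin
and contains the supports of the $Z_y$, and $u$ restricts to the class $[Z_y]$ for every
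$y$. We say that $Z$ is {\em continuous\/} if $W$ has a cover by open sets
$W_i\subseteq T_i\times P$, for holomorphic maps $T_i\to Y$, on which the pulled-back
families are represented.

\begin{prop}\label{prop:cl}
Let $Z$ be continuous, and let $C\subseteq W$ be any closed set containing the supports
of the $Z_y$. There is a canonical class $\cl(Z)\in H^{2c}_C(W)$ restricting to $[Z_y]$
on each fiber. It is additive in $Z$, and compatible with base change in~$Y$, with
restriction to open subsets of $W$, and with enlarging $C$.
\end{prop}

\begin{proof}
Let $u_i\in H^{2c}_{A_i}(W_i)$ represent $Z$ on a cover. By Lemma~\ref{lem:thin}, $u_i$
vanishes off the inverse image of $C$, so we may assume that $A_i$ maps into $C$. Let
$W_\bullet$ be the \v Cech nerve of the cover. In its $k$-th term $W_{[k]}$, let
$A_{[k]}$ be the union of the inverse images of $\coprod A_i$ under the $k+1$
projections. This set is $c$-thin, and the complements of the $A_{[k]}$ form a simplicial
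subspace. Consider the spectral sequence
\[
E_1^{k,l}=H^l_{A_{[k]}}(W_{[k]})\implies
H^{k+l}(W_\bullet,W_\bullet\smallsetminus A_\bullet)\quad.
\]
By Lemma~\ref{lem:thin} the rows $l<2c$ vanish, so the abutment in degree $2c$ is the
kernel of $E_1^{0,2c}\to E_1^{1,2c}$. The element $(u_i)$ lies in this kernel, because
its two pull-backs agree on fibers. Define $\cl(Z)$ to be its image in
$H^{2c}(W_\bullet,W_\bullet\smallsetminus C_\bullet)$, which is $H^{2c}_C(W)$
by~\eqref{eq:descent}.

Two choices of cover and representatives both map to their disjoint union, so they give
the same class. Additivity is seen on a common refinement, and the other compatibilities
are clear from the construction. If $Y$ is a point, the trivial cover gives
$\cl(Z)=[Z]$.
\end{proof}

\subsection{}\label{ss:poly}
By a {\em polyhedron\/} we mean a countable, locally finite, finite-dimensional
simplicial complex $K$. A map from a closed simplex to a complex space $W$ is
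{\em analytic\/} if it extends holomorphically to a neighborhood of the simplex in its
complexified affine span. A map $\sigma:K\to W$ is analytic if it is so on each simplex.
It is {\em subordinate\/} to a cover $\{W_i\to W\}$ if on each simplex it factors through
an analytic map to some $W_i$.

Embed $K$ linearly as a closed subset of $\Rbb^l$, with any $2\dim K+2$ vertices
affinely independent. The complex spans of two simplices then meet in the span of their
common face, and the span of a simplex meets $K$ only in that simplex. At $k\in K$, take
the germ of the union of the complex spans of the simplices containing~$k$. These germs
are locally compatible, so by paracompactness they come from an analytic subset $K_\Cbb$
of a neighborhood of $K$ in $\Cbb^l$. We shrink this neighborhood freely.

An analytic map $\sigma:K\to W$ extends to a continuous map on $K_\Cbb$ which is
holomorphic on each local branch. Its graph is an analytic set homeomorphic to $K_\Cbb$,
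and is embeddable if $W$ is. Replacing $K_\Cbb$ by this graph, we may and will assume that
the extension is holomorphic.

\begin{lemma}\label{lem:poly}
Let $X$ be a closed analytic subset of an embeddable space $W$, and fix a cover of $W$.
There are a polyhedron $K$, a subcomplex $K_0$, and a subordinate analytic map
$\sigma:(K,K_0)\to(W,W\smallsetminus X)$ such that $\sigma^*:H^*_X(W)\to H^*(K,K_0)$ is
injective.
\end{lemma}

\begin{proof}
Analytic singular simplices compute the homology of a complex manifold. Indeed, they are
preserved by barycentric subdivision and by the prism operator of the linear contraction
of a convex open set, so the usual Mayer-Vietoris comparison applies.

Resolving the singularities of the members of the cover, and then of the successive
coskeleta, gives a hypercover $W_\bullet\to W$ whose terms are disjoint unions of
manifolds, and whose $0$-th term factors through the cover (\cite{De}, 6.2.5). Let
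$\Sigma$ be the diagonal of the bisimplicial set of analytic simplices in $W_\bullet$,
and let $\Sigma_0$ consist of the simplices lying over $W\smallsetminus X$. By
\eqref{eq:descent} and the Eilenberg-Zilber theorem, the map
$(|\Sigma|,|\Sigma_0|)\to(W,W\smallsetminus X)$ is an isomorphism on cohomology with any
coefficients, hence on homology. It is analytic and subordinate on each simplex.

The homology of $(W,W\smallsetminus X)$ is countable and vanishes in large degrees.
Choosing generators and repeatedly adjoining bounding chains, we find a countable subpair
of $(\Sigma,\Sigma_0)$ with the same homology. Then $H^*_X(W)$ injects into the cohomology
of a high enough skeleton of this subpair. Forgetting degeneracies and subdividing twice
barycentrically, we may take this skeleton to be a countable finite-dimensional simplicial
complex. Exhaust it by finite subcomplexes $F_i$, and let $K$ be the telescope
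$\bigcup_i F_i\times[i,\infty)$, triangulated so that the projection is simplicial. Let
$K_0$ be the inverse image of the subcomplex. Then $K$ is locally finite, and the
projection is a homotopy equivalence of pairs.
\end{proof}

\begin{corol}\label{cor:loc}
Let $X\subseteq\Omega\subseteq Y\times M$ be a presentation, and let
$\{T_i\times U_i\to\Omega\}$ be a cover, with $T_i\to Y$ holomorphic and $U_i$ open in
$M$. There are an embeddable space~$Y'$, a map $Y'\to Y$, and an open set
$\Omega'\subseteq Y'\times_Y\Omega$ with the following properties.
\begin{enumerate}
\item The pull-back $H^*_X(\Omega)\to H^*_{X'}(\Omega')$ is injective, where $X'$ is the
inverse image of $X$.
\item $\Omega'$ is a union of open sets $V\times U$, where $V$ is a finite union of
closed analytic subsets $V_a$, and each $V_a\to Y$ lifts holomorphically to some $T_i$
with $U\subseteq U_i$.
\end{enumerate}
\end{corol}

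\begin{proof}
Let $\sigma=(y,x):K\to\Omega$ be given by Lemma~\ref{lem:poly}, and let $Y'=K_\Cbb$. For
$k\in K$, a small neighborhood $V\times U$ of $(k,x(k))$ is as in (2), the $V_a$ being the
branches through~$k$. Let $\Omega'$ be the union of these neighborhoods. Since $\sigma$
factors continuously through $\Omega'$, (1) holds.
\end{proof}

The point of (2) is that bounds on the dimensions of the fibers of closed sets survive
finite unions. Bounds available on the members of a cover therefore hold on $\Omega'$.

\subsection{}
The characteristic cycle of a constructible function on a manifold $M$ is the conic
Lagrangian cycle in $T^*M$ determined by $\CC(\Eu_S)=(-1)^{\dim S}[T^*_SM]$. We recall its
functoriality (\cite{KS}, Propositions~9.4.2, 9.4.3, and~8.3.11; see \cite{MS}, \S3, for
the signs).
\begin{itemize}
\item[(C1)] If $\rho:M'\to M$ is a submersion of relative dimension $e$, then
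$\CC(\alpha\circ\rho)=(-1)^e i_*q^*\CC(\alpha)$, where
$T^*M\xleftarrow{q}\rho^*T^*M\xrightarrow{i}T^*M'$.
\item[(C2)] If the projection $p:M\times M'\to M$ is proper on the support of $\alpha$,
then $\CC(p_*\alpha)=q_*i^*\CC(\alpha)$ in cohomology with supports, where
$T^*M\xleftarrow{q}T^*M\times M'\xrightarrow{i}T^*(M\times M')$. Moreover, if $\Lambda$
is a conic isotropic analytic set and $q$ is proper on $i^{-1}\Lambda$, then
$q(i^{-1}\Lambda)$ is isotropic.
\end{itemize}

Now let $T$ be a connected manifold, $U$ a manifold of dimension $n$, and
$\alpha=\sum n_i\Eu_{S_i}$ a constructible function on $T\times U$. Call an irreducible
analytic set {\em horizontal\/} if it is generically submersive over $T$. For horizontal
$S_i$, let $T^*_{S_i/T}\subseteq T\times T^*U$ be the relative conormal space, of
dimension $\dim T+n$. Summing over the horizontal $S_i$, set
\[
\Lambda(\alpha)=\sum(-1)^{\dim S_i-\dim T}\,n_i\,[T^*_{S_i/T}]\quad.
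\]
By Sard's theorem, almost every fiber $\{t\}\times U$ is transversal to a Whitney
stratification. Hence for almost all $t$,
\begin{equation}\label{eq:generic}
|\Lambda(\alpha)|_t=|\CC(\alpha_t)|\qquad\text{and}\qquad
\Lambda(\alpha)_t=\CC(\alpha_t)\quad.
\end{equation}
Here the bars denote supports, and $\Lambda(\alpha)_t$ is the intersection cycle with the
fiber. Among cycles with horizontal components, $\Lambda(\alpha)$ is characterized by
this property. We need Sabbah's specialization theorem (\cite{Sa1}, \S4):
\begin{itemize}
\item[(C3)] If $T$ is a disc, then $|\Lambda(\alpha)|_0$ is Lagrangian and
$\Lambda(\alpha)_0=\CC(\psi\alpha)$.
\end{itemize}

We also need the local flattening theorem of Hironaka, Lejeune-Jalabert, and Teissier
(\cite{HLT}). Let $A\to T$ be a holomorphic map, and $L$ a compact subset of a fiber
$A_t$. Then there are finitely many maps $p_j:T_j\to T$, each a composition of local
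blow-ups with nowhere dense centers, and compact sets $K_j\subseteq T_j$, such that
$\bigcup p_j(K_j)$ is a neighborhood of $t$, and the strict transform of $A$ is flat over
$T_j$ at all points lying over $L$.

\begin{lemma}\label{lem:flat}
Let $X\subseteq\Omega\subseteq Y\times M$ be a presentation, $\alpha\in\Fbb(X\to Y)$,
$y\in Y$, and let $L\subseteq\Omega_y$ be compact. There are a neighborhood
$V\times U\subseteq\Omega$ of $\{y\}\times L$ and a cover of $V$ by connected manifolds
$T$, such that the cycles $\Lambda=\Lambda(\alpha_T)$ on $T\times T^*U$ have the
following properties for {\em every\/} $t\in T$.
\begin{enumerate}
\item $|\Lambda|_t$ is Lagrangian, and $\Lambda_t=\CC(\alpha_t)$.
\item If all the $\alpha_{y'}$, $y'\in Y$, have support of dimension $\le d$, then
$|\Lambda|_t$ meets the zero section in dimension $\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
A resolution of $Y$ is proper, so we may assume that $Y$ is a manifold. Apply local
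flattening to $|\Lambda(\alpha)|\to Y$ and the compact subset $\{y\}\times L$ of the zero
section, and resolve the spaces $T_j$. Since $p_j$ is a local isomorphism on a dense open
set, $|\Lambda(\alpha_{T_j})|$ is contained in the pull-back of the strict transform.
Its fibers thus have dimension $n=\dim M$ at the points over $\{y\}\times L$. Shrink $T_j$
around $K_j\cap p_j^{-1}(y)$, and take $U$ and $V$ small. By semicontinuity the fibers then
have dimension $n$ along the zero section, hence everywhere, as they are conic. The
components of the $p_j^{-1}(V)$ form a cover of $V$.

Given $t\in T$, by Fubini's theorem there is a disc $\Delta\to T$ centered at $t$ such that
\eqref{eq:generic} holds at almost all points of $\Delta$. The restriction of $|\Lambda|$
to $\Delta$ has pure dimension $n+1$, so its components are horizontal. Therefore the
restrictions of $\Lambda$ and $|\Lambda|$ to $\Delta$ are $\Lambda(\alpha_\Delta)$ and its
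support. Now (1) follows from (C3) and (E2). In the situation of (2),
$\Lambda(\alpha_\Delta)$ lies over horizontal subsets of $\Delta\times U$ of dimension
$\le d+1$, and all fibers of these have dimension $\le d$.
\end{proof}

\subsection{Reduction to quasi-finite maps}
The next three lemmas will be used both for the product axiom and for uniqueness. We write
$[s]$ for the characteristic function of the graph of a map $s$, and $\theta$ for the
function $\one\in\Fbb(Y\times\Cbb^d\to Y)$.

\begin{lemma}\label{lem:rho}
For every manifold $M$ there are an open set $M'\subseteq\Cbb^N$ and a holomorphic
submersion $\rho:M'\to M$ with a continuous section.
\end{lemma}

\begin{proof}
Embed $M$ real-analytically in $\Rbb^N$ (\cite{Gr}). The retraction of a tubular
neighborhood onto $M$ is a real-analytic submersion, so it extends to a holomorphic
submersion on a neighborhood of $M$ in $\Cbb^N$.
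\end{proof}

\begin{lemma}\label{lem:proj}
Let $S\to Y$ have a presentation in $Y\times\Cbb^N$ and fibers of dimension $\le d$, and let
$\beta\in\Fbb(S\to Y)$. There are a quasi-finite map $\pi:S\to Y\times\Cbb^d$ over $Y$ and a
function $m\in\Fbb(S\to Y\times\Cbb^d)$ such that
\[
\beta=m\bullet\theta+\beta'\quad,
\]
where every $\beta'_y$ has support of dimension $<d$.
\end{lemma}

\begin{proof}
Fix $e>\dim Y+d$. The space of $e$-tuples $(x_1,\dots,x_e)$ of distinct points in a common
fiber of $S$ has dimension $\le\dim Y+ed$. Polynomial maps $g:\Cbb^N\to\Cbb^d$ of degree
$<e$ take arbitrary values at $e$ distinct points. So by transversality, for almost every
$g$ the locus $g(x_1)=\dots=g(x_e)$ has dimension $\le\dim Y+d<e$. Then
$\pi(y,x)=(y,g(x))$ has no fiber of positive dimension.

Assume first that $Y$ is a connected manifold. Let $S_i$ be the components of $S$ of
dimension $\dim Y+d$, and let $n_i$ be the general value of $\beta$ on $S_i$. Set
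$m(s)=\sum n_i\deg_s(\pi|_{S_i})$, where $\deg_s$ is the local degree. This function is
constructible and satisfies conservation of number. The difference
$\beta'=\beta-m\bullet\theta$ lies in $\Fbb(S\to Y)$, and its support $S'$ has dimension
$<\dim Y+d$. Given $y$, choose a disc centered at $y$ over which almost all fibers of $S'$
have dimension $<d$. By (E2), $\beta'_y$ is supported in the central fiber of the
horizontal components of $S'$ over this disc, which has dimension $<d$.

In particular, for $s\in S_y$ and almost all $w$ near $g(s)$, $m(s)$ is the sum of the values
of $\beta$ at the points of $\pi^{-1}(y,w)$ near $s$. So $m_y$ depends only on $\beta_y$.
For general $Y$, the function constructed over a resolution of $Y$ therefore descends to a
constructible function $m$ on $S$. Let $s\in S$, and restrict $\pi$ to a neighborhood of $s$
on which it is finite, with $s$ as the only point over $\pi(s)$. The pull-back of $\pi_*m$ to
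the resolution is locally constant, with value $m(s)$ over $\pi(s)$. By properness $\pi_*m$ is
constant near $\pi(s)$, and this is conservation of number.
\end{proof}

\begin{lemma}\label{lem:split}
Let $S\subseteq\Omega\subseteq Y\times M$ be a presentation of a quasi-finite map, and let
$m\in\Fbb(S\to Y)$. Each point of $\Omega$ has arbitrarily small neighborhoods $V\times U$
such that $V$ has a cover by connected manifolds $T$ on which
\[
m_T=n_1[s_1]+\dots+n_e[s_e]\quad,
\]
for holomorphic maps $s_i:T\to U$ with graphs in $S_T$.
\end{lemma}

\begin{proof}
Choose $V\times U$ so that $S\cap(V\times U)$ is finite over $V$. After resolving, we may
assume that $V$ is a connected manifold. Off a nowhere dense analytic subset of $V$, $S$ is
an unramified covering, of degree $e$ say. Take the closure, in the $e$-fold fiber product, of
the set of orderings of its fibers, and let $T$ run over the components of a resolution of
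this closure. Let $s_i$ be the tautological sections, and $n_i$ the general value of $m$ along
$s_i$. Then $m_T-\sum n_i[s_i]$ satisfies conservation of number and vanishes over a dense
subset of $T$, so it is zero.
\end{proof}


\section{Existence of the bivariant Chern class}\label{sec:exist}

\subsection{The class}\label{ss:class}
Let $X\subseteq\Omega\subseteq Y\times M$ be a presentation, $n=\dim M$, and
$\alpha\in\Fbb(X\to Y)$. Let $C_\alpha$ be the closure of $\bigcup_y\{y\}\times|\CC(\alpha_y)|$
in the pull-back of $T^*M$ to $\Omega$. This is a conic set lying over $X$.

For $r\ge n$, let $E$ be the total space of the bundle $T^*M\otimes\cO(-1)$ on
$\Omega\times\Pbb^r$. Trivializing $\cO(-1)$ locally, a conic subset or cycle in $T^*M$
determines one of the same codimension in $T^*M\otimes\cO(-1)$, which we denote by the same
symbol. By Lemma~\ref{lem:flat}, the family of cycles $\CC(\alpha_y)$ in $E$ is continuous:
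over $T\times U$ it is represented by the class of $\Lambda(\alpha_T)$. So
Proposition~\ref{prop:cl} gives a class
\[
\Phi(\alpha)\in H^{2n}_{C_\alpha}(E)\quad.
\]
Its restriction to the zero section gives an element of
$H^{2n}_{X\times\Pbb^r}(\Omega\times\Pbb^r)$. Write this element as
$\sum_{j=0}^n\gamma_j(\alpha)\,h^j$, where $h=c_1(\cO(1))$.

\begin{defin}
We set $\gamma(\alpha)=\sum_j\gamma_j(\alpha)$, with
$\gamma_j(\alpha)\in H^{2n-2j}_X(\Omega)=H^{-2j}(X\to Y)$.
\end{defin}

By construction $\gamma$ is additive, and commutes with base change and with restriction to
open subsets of $\Omega$. We call $\alpha$ {\em tame\/} if $C_\alpha$ is $n$-thin. By
Lemma~\ref{lem:flat} and Corollary~\ref{cor:loc}, we can make $\alpha$ tame by a base change
and a restriction which together are injective on $H^*_X(\Omega)$. For tame $\alpha$, the class
$\Phi(\alpha)$ is determined by its fibers (Lemma~\ref{lem:thin}). For example, this shows that
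for tame $\alpha$ it is compatible with the inclusions $\Pbb^r\subseteq\Pbb^{r+1}$. Hence
$\gamma(\alpha)$ is independent of $r$, for all $\alpha$.

\subsection{Submersions and push-forwards}

\begin{prop}\label{prop:smooth}
Let $\rho:M'\to M$ be a submersion. Then
\[
\gamma(\alpha\circ\rho)=c(T_\rho)\cup\rho^*\gamma(\alpha)
\]
in $H^*_{\rho^{-1}X}(\rho^{-1}\Omega)$. In particular, $\gamma(\one_M)=c(TM)\cap[M]$.
\end{prop}

\begin{proof}
Cover $\rho^{-1}\Omega$ by the sets $T\times\rho^{-1}(U)$, with $T$ and $U$ as in
Lemma~\ref{lem:flat}. By Corollary~\ref{cor:loc}, it suffices to treat tame $\alpha$. With
notation as in (C1),
\[
\Phi(\alpha\circ\rho)=(-1)^e\,i_*q^*\Phi(\alpha)\quad.
\]
Indeed, both sides are supported on the $(n+e)$-thin set $i(q^{-1}C_\alpha)$, so the equality
may be checked on fibers and locally on $\Pbb^r$, where it is (C1). On restricting to the zero
section, $(-1)^ei_*$ becomes multiplication by
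\[
(-1)^e c_e(T^*_\rho\otimes\cO(-1))=\sum_j c_{e-j}(T_\rho)\,h^j\quad.
\]
The formula follows. The last assertion is the case of the map $M\to pt$.
\end{proof}

\begin{prop}\label{prop:push}
The class $\gamma(\alpha)\in\Hbb(X\to Y)$ does not depend on the presentation, and $\gamma$
commutes with proper push-forwards.
\end{prop}

\begin{proof}
Let $X_1\subseteq\Omega\subseteq Y\times M$ and $X\subseteq\Omega\times M'$ be presentations
such that the projection $p$ maps $X$ properly into $X_1$. We claim that
\begin{equation}\label{eq:push}
\gamma(p_*\alpha)=p_*\gamma(\alpha)\qquad\text{in } H^*_{X_1}(\Omega)\quad.
\end{equation}
Given $(y,x)\in\Omega$, apply Lemma~\ref{lem:flat} to $\alpha$ and the compact set
$L=X\cap p^{-1}(y,x)$. Since $p$ is proper on $X$, we obtain a neighborhood $V\times U$ of
$(y,x)$ and a cover $\{T\to V\}$ such that $|\Lambda(\alpha_T)|$ has Lagrangian fibers over all
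of $T\times U\times M'$. With notation as in (C2), the set $q(i^{-1}|\Lambda(\alpha_T)|)$ is
analytic by Remmert's theorem, and has isotropic fibers. By Corollary~\ref{cor:loc}, applied to
$X_1\subseteq\Omega$, we may therefore assume that $\alpha$ is tame and that
$q(i^{-1}C_\alpha)$ is $n$-thin. Then $\Phi(p_*\alpha)=q_*i^*\Phi(\alpha)$, by
Lemma~\ref{lem:thin} and (C2). Restricting to the zero section gives \eqref{eq:push}.

Given two presentations $X\subseteq\Omega_i\subseteq Y\times M_i$, the diagonal embeds $X$ as a
closed subset of both $\Omega_1\times M_2$ and $\Omega_2\times M_1$. These open subsets of
$Y\times M_1\times M_2$ give the same class, by restriction to their intersection. By
\eqref{eq:push}, this class agrees with those given by $\Omega_1$ and $\Omega_2$. Finally, any
proper map $X\to X_1$ is of the form considered in \eqref{eq:push}, as one sees by embedding $X$
in a manifold~$M'$.
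\end{proof}

\subsection{Products}
For $\alpha\in\Fbb(X\to Y)$ and $\beta\in\Fbb(Y\to Z)$, set
\[
D(\alpha,\beta)=\gamma(\alpha\bullet\beta)-\gamma(\alpha)\bullet\gamma(\beta)\quad.
\]
We first show that this vanishes for the two kinds of factors appearing in Lemma~\ref{lem:proj}.

\begin{lemma}\label{lem:prod1}
If $Y=Z\times\Cbb^d$, then $D(\alpha,\theta)=0$.
\end{lemma}

\begin{proof}
Present $X$ in $\Omega=Z\times\Cbb^d\times M$. Since $\gamma(\theta)=1\in H^0(Z\times\Cbb^d)$, we
have to show that $\gamma(\alpha\bullet\theta)$ and $\gamma(\alpha)$ are the same element of
$H^*_X(\Omega)$. Let $B=Z\times\Cbb^d\times\Cbb$, and define a function on
$B\times(\Cbb^d\times M)$ by
\[
\tilde\alpha(z,v,t;u,x)=\alpha(z,v+tu,x)\quad.
\]
It is the product of a pull-back of $\alpha$ with $\theta$, so it satisfies the local Euler
condition over $B$. Restricting $\gamma(\tilde\alpha)$ to $u=0$ gives a class in
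$H^*_{X\times\Cbb}(\Omega\times\Cbb)$, whose restrictions to $t=0$ and $t=1$ agree by homotopy
invariance. For $t=0$ we get $\gamma(\alpha)$, by Proposition~\ref{prop:smooth}. For $t=1$, the
function $\tilde\alpha$ is the pull-back of $\alpha\bullet\theta$ along $Z\times\Cbb^d\to Z$, in a
presentation modified by the translation $u\mapsto v+u$. So we get $\gamma(\alpha\bullet\theta)$.
\end{proof}

\begin{lemma}\label{lem:prod2}
If $Y\to Z$ is quasi-finite, then $D(\alpha,\beta)=0$.
\end{lemma}

\begin{proof}
Choose closed embeddings $Y\subseteq Z\times N$ and $X\subseteq Y\times M$, and take
$r\ge c:=\dim N+\dim M$. By Lemma~\ref{lem:split}, locally on $Z\times N$ and after passing to a
cover $\{T\}$ of the base, $\beta$ is a combination of finitely many graphs of maps $T\to Y$. Pull
back along each of these maps the cover given by Lemma~\ref{lem:flat} for $\alpha$, and take the
fiber product over $T$. We obtain a cover of $Z\times N\times M$ such that, on each member, $\beta$
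is supported on finitely many graphs and $\alpha$ is tame along each of them.

Apply Corollary~\ref{cor:loc} to this cover and to $X$. After a base change, it suffices to prove
the identity on the resulting open set $\Omega'\subseteq Z\times N\times M$. Let $S\subseteq Y$ be
the support of $\beta$. Let $C$ be the set of covectors in $T^*N\times T^*M$, based at points of
$\Omega'\cap(S\times M)$, whose second component lies in $C_{\alpha_S}$. By part (2) of the
corollary, $C$ is $c$-thin over $Z$.

The class $\Phi(\beta)$ is supported over $S$, so its cup product with $\Phi(\alpha_S)$ is defined.
Over $\Omega'$ this product is supported on $C$. On the fiber over $z\in Z$ it is the class of
\[
\sum_{y\in S_z}\beta(y)\,[T^*_yN]\times\CC(\alpha_y)=\CC\big((\alpha\bullet\beta)_z\big)\quad.
\]
By Lemma~\ref{lem:thin}, the product equals $\Phi(\alpha\bullet\beta)$. Restricting to the zero
section gives $\gamma(\alpha)\bullet\gamma(\beta)=\gamma(\alpha\bullet\beta)$.
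\end{proof}

\begin{theorem}\label{thm:exist}
The transformation $\gamma$ is a bivariant Chern class, defined for all holomorphic maps of
embeddable complex spaces.
\end{theorem}

\begin{proof}
It remains to show that $D(\alpha,\beta)=0$ in general. Present $Y$ in
$\Omega\subseteq Z\times N$, and embed $X$ in $Y\times M$. Let $\rho:N'\to N$ be as in
Lemma~\ref{lem:rho}. By Proposition~\ref{prop:smooth}, pulling back $\alpha$ and $\beta$ along
$\rho$ replaces $D(\alpha,\beta)$ by $c(T_\rho)\cup\rho^*D(\alpha,\beta)$. This operation is
injective, because $\rho$ has a section. So we may assume that $N$ is open in an affine space.

Under this assumption we argue by induction on the largest dimension $d$ of the supports of the
$\beta_z$, starting from $\beta=0$. Apply Corollary~\ref{cor:loc} to $X\subseteq\Omega\times M$ and
to the cover given by Lemma~\ref{lem:flat} for $\beta$. After the base change, replace $X$ by its
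intersection with $\Omega'$, and $Y$ by its intersection with the projection of $\Omega'$. By
Lemma~\ref{lem:flat}(2), the support $S$ of $\beta$ now has fibers of dimension $\le d$. By the
projection formula and Proposition~\ref{prop:push}, we may replace $Y$ by $S$.

Write $\beta=m\bullet\theta+\beta'$ as in Lemma~\ref{lem:proj}. Then $D(\alpha,\beta')=0$ by
induction, while Lemmas~\ref{lem:prod1} and~\ref{lem:prod2} give
\begin{align*}
\gamma(\alpha\bullet m\bullet\theta)&=\gamma(\alpha\bullet m)\bullet\gamma(\theta)\\
&=\gamma(\alpha)\bullet\gamma(m)\bullet\gamma(\theta)
=\gamma(\alpha)\bullet\gamma(m\bullet\theta)\quad.\qedhere
\end{align*}
\end{proof}

\begin{corol}\label{cor:conseq}
Let $f:X\to Y$ be a holomorphic map of embeddable spaces.
\begin{enumerate}
\item If $Y$ is a point, then $\gamma=c_*$. In general, $\gamma(\alpha)$ restricts to
$c_*(\alpha_y)$ on each fiber, and $c_*(\alpha\cdot f^*\beta)=\gamma(\alpha)\bullet c_*(\beta)$ for
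every constructible function $\beta$ on~$Y$.
\item If $f$ is smooth, with orientation class $[f]$, then $\gamma(\one_X)=c(T_f)\bullet[f]$.
\end{enumerate}
\end{corol}

\begin{proof}
(1) By resolution of singularities, every constructible function is a finite combination of proper
push-forwards of functions $\one_M$, with $M$ a possibly disconnected manifold. So every bivariant
Chern class equals $c_*$ over a point. The other assertions are instances of the axioms.

(2) We may assume that $f$ has constant relative dimension $e$. In a presentation, the conormal
spaces of the fibers form a subbundle of $T^*M|_X$ with quotient $T^*_f$. By Lemma~\ref{lem:thin},
$\Phi(\one_X)$ is $(-1)^e$ times the Thom class of the corresponding subset of $E$. Its restriction
to the zero section is the Thom class of $X$ in $\Omega$, which is $[f]$, multiplied by
$(-1)^ec_e(T_f^*\otimes\cO(-1))$.
\end{proof}


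\section{Uniqueness of the bivariant Chern class}\label{sec:unique}

\subsection{Nonsingular targets}
Let $\gamma'$ be any bivariant Chern class, and set $\delta=\gamma'-\gamma$. We call $\alpha$
{\em determined\/} if $\delta(\alpha)=0$. Determined functions are closed under sums, products, proper
push-forwards, and pull-backs. The first part of the next lemma is Yokura's theorem (\cite{Yo}).

\begin{lemma}\label{lem:yokura}
If $Y$ is a manifold, then every $\alpha\in\Fbb(X\to Y)$ is determined. For arbitrary $Y$, the map
$\delta$ commutes with restriction to open subsets of $X$, and
$\delta(\alpha\circ\rho)=c(T_\rho)\cup\rho^*\delta(\alpha)$ in the situation of
Proposition~\ref{prop:smooth}.
\end{lemma}

\begin{proof}
The case of a point was noted in the proof of Corollary~\ref{cor:conseq}. If $Y$ is a manifold, then
\[
0=\delta(\alpha\bullet\one_Y)=\delta(\alpha)\bullet(c(TY)\cap[Y])\quad,
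\]
and the product with $c(TY)\cap[Y]$ is an isomorphism.

Next, $\alpha\circ\rho=\one\bullet\alpha$, where $\one\in\Fbb(\rho^{-1}X\to X)$ is pulled back from
$\Fbb(M'\to M)$ and is therefore determined. Thus
$\delta(\alpha\circ\rho)=\gamma(\one)\bullet\delta(\alpha)$, which is the stated formula by
Corollary~\ref{cor:conseq}(2). Restriction to an open subset is the case in which $X\subseteq M$ and
$\rho$ is an open embedding.
\end{proof}

\subsection{Finite quotients}

\begin{lemma}\label{lem:cyclic}
Let a group $G$ of prime order act on an affine variety $Z$. Then the function $\nu_Z(z)=|G_z|$, which
lies in $\Fbb(Z\to Z/G)$, is determined.
\end{lemma}

\begin{proof}
Embed $Z$ equivariantly in a representation, and project away from the invariant vectors. This gives an
equivariant map from $Z$ to a representation $V$ with $V^G=0$, whose zero set is $Z^G$. We may enlarge
$V$ at will. The group acts freely on $V\smallsetminus0$, so the finite map
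$Z\to(Z/G)\times_{V/G}V$ is bijective. Push-forward along it is an isomorphism on $\Hbb$, and takes
$\nu_Z$ to the pull-back of $\nu_V$. Thus it suffices to show that the component of $\delta(\nu_V)$ of
a given even degree $i$ vanishes when $\dim V$ is large.

Let $f:V\to Y=V/G$ be the quotient map, and let $j:Y^*\to Y$ be the inclusion of
$(V\smallsetminus0)/G$. There is an exact sequence
\[
0\longrightarrow\Zbb_Y\longrightarrow f_*\Zbb_V\longrightarrow j_!\cL\longrightarrow0\quad,
\]
where the dual of the local system $\cL$ corresponds to the augmentation ideal $I\subseteq\Zbb[G]$.
Applying $\Ext^i(-,\Zbb_Y)$ gives an exact sequence
\[
H^i(Y^*,\cL^\vee)\longrightarrow H^i(V\to Y)\longrightarrow H^i(Y)\quad.
\]
For $i<2\dim V-1$ the first group is $H^i(G,I)$. This vanishes for $i\le0$. For $i\ge2$ it equals
$H^{i-1}(G,\Zbb)$, which vanishes because $i$ is even. So $H^i(V\to Y)$ injects into $H^i(Y)$, and hence
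into $H^i(Y^*)$, since $Y$ is contractible. But $Y^*$ is a manifold, so $\delta(\nu_V)$ vanishes over it
by Lemma~\ref{lem:yokura}.
\end{proof}

\begin{lemma}\label{lem:sym}
Let $\varphi:J\to\Pbb^N$ be a morphism from an affine variety. Then the function
\[
\mu([z_1,\dots,z_e],x)=\#\{i:\varphi(z_i)=x\}
\]
on $(J^e/\fS_e)\times\Pbb^N$ is determined, as a bivariant function over $J^e/\fS_e$.
\end{lemma}

\begin{proof}
Let $Z=J^e$, and let $P\subseteq\fS_e$ be a Sylow $p$-subgroup. By the transfer for orbit spaces
(\cite{Bre}, Chapter~III), the kernel of the pull-back along $Z/P\to Z/\fS_e$, on cohomology with
supports, is killed by $[\fS_e:P]$. These indices have no common factor as $p$ varies. So it suffices to
show that the pull-back of $\mu$ to each $Z/P$ is determined.

For subgroups $H\subseteq H'$ of $P$, define $\nu_{H,H'}\in\Fbb(Z/H\to Z/H')$ by
$\nu_{H,H'}(Hz)=[H'_z:H_z]$. Let $i$ run over representatives of the $P$-orbits in $\{1,\dots,e\}$, with
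stabilizers $P_i$. The pull-back of $\mu$ is the sum of the push-forwards of the $\nu_{P_i,P}$ along the
maps
\[
Z/P_i\longrightarrow(Z/P)\times\Pbb^N\quad,\qquad P_iz\mapsto(Pz,\varphi(z_i))\quad.
\]
Since $P$ is a $p$-group, there is a chain $P_i=H_0\subset\dots\subset H_l=P$ in which each subgroup is
normal of index $p$ in the next. Then
$\nu_{P_i,P}=\nu_{H_0,H_1}\bullet\dots\bullet\nu_{H_{l-1},H_l}$. Each factor is determined, by
Lemma~\ref{lem:cyclic} for the action of $H_{k+1}/H_k$ on $Z/H_k$.
\end{proof}

\subsection{Quasi-finite maps}
A general family of zero-cycles is not induced from a symmetric product: its coefficients may be
negative, and its points may escape. We will see that over a polyhedron it is so induced up to homotopy,
near a given section, and that this suffices.

\begin{prop}\label{prop:qf}
Let $S\subseteq\Omega\subseteq Y\times\Cbb^N$ be a presentation of a quasi-finite map. Then every
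$m\in\Fbb(S\to Y)$ is determined.
\end{prop}

\begin{proof}
We may assume $N\ge1$. Let $\Abb$ be the free simplicial abelian group on the analytic simplices of
$\Pbb^N$, modulo the simplices that miss the origin $0\in\Cbb^N\subseteq\Pbb^N$. Its homotopy groups are
$H_*(\Pbb^N,\Pbb^N\smallsetminus0)$, so $\Abb$ is a Kan complex of type $K(\Zbb,2N)$. We order the
vertices of polyhedra, and view polyhedra as simplicial sets.

{\em Step 1.} A simplicial map $a:K\to\Abb$ assigns to each simplex a combination $\sum n_is_i$ of
analytic maps. Complexify these maps, and form $\sum n_i[s_i]$ over the corresponding branch of
$K_\Cbb$. Simplices missing the origin contribute nothing near $K\times0$, so these functions patch to a
constructible function $m_a$ on a neighborhood of $K\times0$ in $K_\Cbb\times\Cbb^N$. Its support is
quasi-finite over $K_\Cbb$. Conservation of number holds over each branch, hence over $K_\Cbb$. Let
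\[
\delta(a)\in H^*(K)
\]
be the restriction of $\delta(m_a)$ to $K\times0$. By Lemma~\ref{lem:yokura} it does not depend on the
neighborhood.

Since $\delta$ commutes with pull-backs, $\delta(a)$ is natural for order-preserving simplicial maps.
Applying this to $K\times\Delta^1$ shows that it depends only on the homotopy class of $a$. By simplicial
approximation, any continuous map $K\to L$ is represented up to homotopy by order-preserving maps
$K\leftarrow K'\to L$, where $K'$ is a subdivision of $K$ and the first map is a homotopy equivalence.
Hence $\delta(a)$ is natural for all continuous maps of polyhedra.

{\em Step 2.} We claim that $\delta(a)=0$ for all $a$. Let $J$ be the smooth affine variety of idempotent
matrices of size $N+1$ and rank one. Taking images gives a homotopy equivalence $\varphi:J\to\Pbb^N$. Let
$Q$ be the simplicial set of analytic simplices of $J$, with a base point not lying over $0$. Consider
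the maps
\[
\SP^\infty Q\longrightarrow\widetilde\Zbb[Q]\longrightarrow\Abb\quad,
\]
where $\SP^\infty Q=\bigcup_eQ^e/\fS_e$, and $\widetilde\Zbb[Q]$ is the reduced free abelian group. The
first is a weak equivalence by the Dold-Thom theorem (\cite{DT,Sp}), as $Q$ is connected. The second is a
homomorphism which is an isomorphism on $\pi_{2N}=\Zbb$, so it has a section up to homotopy.

Since $K(\Zbb,2N)$ has finite type, there is a $(\dim K+1)$-connected map $b$ from a finite polyhedron $L$
to $|\Abb|$. Then $a$ factors through $b$ up to homotopy, so it suffices to show that $\delta(b)=0$. Lift
$b$ to $|\SP^\infty Q|$ up to homotopy. After subdividing $L$ we may assume that the lift is simplicial
(\cite{Kan}), and that $b$ is its composite with the maps above. As $L$ is finite, the lift lands in some
$Q^e/\fS_e$, and so it defines an analytic map $L\to J^e/\fS_e$. Near $L\times0$, the function $m_b$ is
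the pull-back of $\mu$ along the complexification of this map. Lemma~\ref{lem:sym} now proves the claim.

{\em Step 3.} Apply Lemma~\ref{lem:poly} to the cover of $\Omega$ given by Lemma~\ref{lem:split}. We obtain
\[
\sigma=(y,x):(K,K_0)\longrightarrow(\Omega,\Omega\smallsetminus S)\quad,
\]
and we have to show that $\sigma^*\delta(m)=0$. Pull $m$ back to $K_\Cbb$ along $y$, and translate by $-x$.
Since $\sigma$ is subordinate to the cover, the germ of the resulting function along $\tau\times0$, over
the span of a simplex $\tau$, is a combination of graphs of analytic maps. Graphs of distinct analytic maps
on $\tau$ passing through $0$ have linearly independent germs. So this combination is a well-defined
element $a(\tau)$ of $\Abb$, compatible with faces. Thus the function is $m_a$, for a simplicial map
$a:K\to\Abb$. Its support misses $K_0\times0$, so $a$ vanishes on $K_0$. The class $\sigma^*\delta(m)$ is
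the restriction of $\delta(m_a)$ to the pair $(K,K_0)\times0$.

Embed $K_0$ as a subcomplex of a contractible polyhedron $C$. For example, exhaust $K_0$ by finite
subcomplexes $F_i$, and let $C$ be the union of $K_0\times[0,\infty)$ and the sets
$\mathrm{Cone}(F_i)\times[i,\infty)$ inside $\mathrm{Cone}(K_0)\times[0,\infty)$. Let
$K^+=K\cup_{K_0}C$, and extend $a$ by zero to $a^+:K^+\to\Abb$. The support of $m_{a^+}$ misses
$C\times0$. So $\delta(m_{a^+})$ restricts to a class in $H^*(K^+,C)$, which corresponds to
$\sigma^*\delta(m)$ by excision. Its image in $H^*(K^+)$ is $\delta(a^+)$, which is zero by Step~2. Since
$C$ is contractible, $H^*(K^+,C)\to H^*(K^+)$ is injective. Hence $\sigma^*\delta(m)=0$.
\end{proof}

\subsection{Arbitrary maps}

\begin{theorem}\label{thm:unique}
The transformation $\gamma$ of Theorem~\ref{thm:exist} is the only bivariant Chern class on the category
of embeddable complex spaces and holomorphic maps.
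\end{theorem}

\begin{proof}
We must show that every $\alpha\in\Fbb(X\to Y)$ is determined. By Lemmas~\ref{lem:rho}
and~\ref{lem:yokura}, we may assume that $X$ is presented in $Y\times\Cbb^N$. We use induction on the
largest dimension $d$ of the supports of the $\alpha_y$, starting from $\alpha=0$.

The map $\delta$ commutes with base change and with restriction to open sets. So by
Lemma~\ref{lem:flat}(2) and Corollary~\ref{cor:loc}, we may assume that the support $S$ of $\alpha$ has
fibers of dimension $\le d$. Since $\delta$ commutes with push-forward, we may replace $X$ by $S$.
Lemma~\ref{lem:proj} then gives $\alpha=m\bullet\theta+\alpha'$. Here $m$ is determined by
Proposition~\ref{prop:qf}, $\theta$ is determined because it is pulled back from a point, and $\alpha'$ is
determined by induction.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:unique} applies $\gamma'$ to auxiliary maps, whose cellularity we have not
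examined. Thus it does not by itself compare $\gamma$ with a construction that is only defined for cellular
maps. Over nonsingular targets, $\gamma$ agrees with the class of \cite{Br}, by \cite{Yo}.
\qede\end{remark}


\end{document}
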